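\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{subsubsection}
\newtheorem{introthm}[subsection]{Theorem}
\newtheorem{introconj}[subsection]{Conjecture}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[subsubsection]{Remark}
\newcommand{\C}{\mathbb{C}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{A uniform Tate--Voloch theorem for curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a uniform version of the Tate--Voloch conjecture for curves with good reduction. If $X$ is a smooth projective curve of genus at least two over the integers of $\C$, then at most $N$ torsion points of its Jacobian lie within distance $\varepsilon$ of $X$, where $\varepsilon$ and $N$ depend only on $X$ modulo $p$. The same holds for a subgroup of rank $r$, with a bound exponential in $r$, if one counts balls of a fixed radius instead of points. We also show that the orders of the torsion points on $X$ need not be locally bounded as $X$ varies.
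\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $A$ be an abelian variety over $\C$ and $X\subset A$ a closed subvariety. The torsion subgroup of $A(\C)$ is discrete. Since $X(\C)$ is in general far from compact, this does not prevent torsion points from approaching $X$. Write $d(P,X)$ for the $p$-adic distance from a point $P$ to $X$. Tate and Voloch \cite{TV} made the following conjecture, more generally for semiabelian varieties.

\begin{introconj}\label{conj:TV}
There exists $\varepsilon>0$ such that every torsion point $P\in A(\C)$ with $d(P,X)\leq\varepsilon$ lies on $X$.
\end{introconj}

They proved it for tori. Scanlon \cite{Sc98}, \cite{Sc99} proved it when $A$ is defined over a finite extension of $\Q_p$, using the Galois action on torsion points; see also \cite{Bu96a}. His theorem treats one abelian variety at a time.

Suppose now that $X$ is a curve of genus $g\geq2$ in its Jacobian $J$. By Raynaud's theorem \cite{Ra}, the conjecture then says that a thin enough tube around $X$ contains finitely many torsion points. For points on $X$ itself much more is known. By the work of Dimitrov--Gao--Habegger \cite{DGH} and K\"uhne \cite{Ku}, a subgroup of $J(\C)$ of rank $r$ meets $X$ in at most $c(g)^{r+1}$ points. Their proofs rest on heights, and do not see points which are merely close to $X$ at one place. The earlier $p$-adic bounds also concern points on $X$, and they require an unramified base \cite{Bu96b} or very degenerate reduction \cite{KRZ}.

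It is therefore natural to ask whether Conjecture \ref{conj:TV} holds uniformly as $X$ varies in a $p$-adic family. We answer this question for curves with good reduction. Let $\cO$ be the ring of integers of $\C$. Distances on an abelian scheme over $\cO$ are measured by congruences, so that $d(P,Q)\leq p^{-t}$ when $P\equiv Q$ modulo $p^t$. Curves are assumed to have geometrically connected fibers, and $X$ may be embedded in $J$ by any divisor of degree one.

\begin{introthm}\label{thm:torsion}
Let $X_1$ be a smooth projective curve of genus $g\geq2$ over $\cO$, and let $\delta>0$ be rational. There exist $\varepsilon>0$ and $N$ such that, for every smooth projective curve $X$ over $\cO$ which is isomorphic to $X_1$ modulo $p^\delta$,
$$\#\{P\in J(\C)_{\mathrm{tors}}: d(P,X)\leq\varepsilon\}\leq N.$$
\end{introthm}

There is no condition on $p$ or on the field of definition. The curves $X$ fill out a whole polydisc in the moduli space, which is not compact, and they include curves with transcendental moduli. For curves with good reduction over a fixed finite extension $E$ of $\Q_p$ there are finitely many possible special fibers, so the constants depend only on $g$ and $E$.

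Theorem \ref{thm:torsion} comes from a statement about subgroups of finite rank, where the rank of $\Gamma$ is $\dim_\Q\Gamma\otimes\Q$. Such a group need not be discrete, so we count balls.

\begin{introthm}\label{thm:main}
Let $X_1$ and $\delta$ be as above. There exist $\varepsilon>0$, $\rho<1$ and $\kappa$ with the following property. For every $X$ as in Theorem \ref{thm:torsion} and every subgroup $\Gamma\subset J(\C)$ of finite rank $r$, the set
$$\{P\in\Gamma: d(P,X)\leq\varepsilon\}$$
is covered by $\kappa^{r+1}$ closed balls of radius $\rho$.
\end{introthm}

Note that not even one residue disc of $X(\C)$ is covered by finitely many balls of radius $\rho<1$. The exponential dependence on $r$ is necessary (Remark \ref{rem:sharp}).

One might hope for a stronger kind of uniformity, in which the \emph{orders} of the torsion points in the tube stay bounded when $X$ is slightly perturbed. This is false, even for points lying on the curve.

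\begin{introthm}\label{thm:orders}
Let $p\geq5$. There is a family $X_u$ of smooth pointed curves of genus two over $\cO$, parametrized by the disc $|u|<1$, and a sequence $u_n$ converging in this disc, such that $X_{u_n}$ contains a torsion point of order at least $p^n$.
\end{introthm}

We do not treat bad reduction or subvarieties of higher dimension. We also do not know whether the constants in Theorem \ref{thm:main} can be made to depend only on $g$ and $p$.

To prove Theorem \ref{thm:main} we move the problem to characteristic $p$. After decreasing $\delta$, every $X$ is constant modulo $p^\delta$, with special fiber $X_0$ defined over a finite field. The ring $\cO/p^\delta$ is also a quotient of the ring of integers of the tilt $K$ of $\C$. So points of $\Gamma$ near $X$ give points near $X_0$ in a finitely generated group of $K$-points. The precision is only $p^\delta$, however small $\varepsilon$ may be.

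The main step is to regain the lost precision. We show that, outside a bounded number of balls, each of these points can be moved very close to $X_0$ by one of a bounded number of small translations (Proposition \ref{prop:key}). The reason is that a point near $X_0$ is almost determined by the chord joining it to its nearest neighbor, and that up to Frobenius there are few such chords. Back in characteristic zero, the points are then close to translates of Teichm\"uller lifts of points of $X_0$. Raynaud's theorem, applied over the universal deformation ring of $X_0$, shows that few such lifts are close to $X$ (Proposition \ref{prop:teich}).

Several ingredients come from earlier work. Lifting a point and multiplying by a power of $p$ is the device used by Raynaud \cite{Ra}, and by Drinfeld in his proof of the Serre--Tate theorem \cite{Ka}. Tilting was applied to problems of Tate--Voloch type by Xie \cite{Xie} and Qiu \cite{Qiu}. Proposition \ref{prop:key} is an approximate and quantitative analogue of the description by Frobenius orbits in \cite{MS}, and its use of finite quotients of the group and of the canonical map is similar to \cite{BV}.

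The argument in characteristic $p$ occupies \S\ref{sec:charp}. Teichm\"uller lifts are studied in \S\ref{sec:teich}, and Theorems \ref{thm:torsion} and \ref{thm:main} are deduced in \S\ref{sec:proofs}. Theorem \ref{thm:orders} is proved in \S\ref{sec:orders}.

\section{Points near a constant curve}\label{sec:charp}

\subsection{Balls and finite morphisms}

\subsubsection{}\label{sss:tilt}
Normalize the valuation of $\C$ by $v(p)=1$. Let $k=\bar\F_p$ be its residue field and $W=W(k)\subset\cO$. Let $K$ be the tilt of $\C$ \cite[\S3]{Sch}. It is a complete algebraically closed field of characteristic $p$, and $k\subset\cO_K$ maps isomorphically onto its residue field. There is a homomorphism of $W$-algebras $\theta:W(\cO_K)\to\cO$, and we put $b^\sharp=\theta([b])$. For $0<t\leq1$ the map $b\mapsto b^\sharp$ induces an isomorphism of $k$-algebras
$$\cO_K/\{v\geq t\}\xrightarrow{\sim}\cO/\{v\geq t\}.$$
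We denote this ring by $\bar\cO_t$.

\subsubsection{}
Let $L$ be $\C$ or $K$, and let $Z$ be a projective scheme of finite presentation over $\cO_L$, so that $Z(L)=Z(\cO_L)$. For $x,y\in Z(L)$, let $v(x,y)\in[0,\infty]$ be the valuation of the ideal of $\cO_L$ which defines the locus $x=y$. For $t>0$, a \emph{$t$-ball} is a class of the equivalence relation $v(x,y)\geq t$. Morphisms over $\cO_L$ carry $t$-balls into $t$-balls. On an abelian scheme we write $v(P)=v(P,0)$, so that $v(P,Q)=v(P-Q)$.

If $Y\subset Z$ is a closed subscheme of finite presentation, let $v_Y(x)$ be the valuation of the pullback of its ideal along $x$. When $Y$ is smooth and $t>0$, Hensel's lemma shows that $v_Y(x)\geq t$ if and only if the $t$-ball of $x$ meets $Y(L)$. The distances in the introduction are
$$d(P,Q)=p^{-v(P-Q)},\qquad d(P,X)=p^{-v_X(P)}.$$
Schemes over $k$ are regarded as schemes over $\cO_K$ by base change.

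\begin{lemma}\label{lem:finite}
Let $\phi:Z'\to Z$ be a finite morphism of projective $k$-schemes. There are integers $D,M\geq1$ such that, for every $t>0$, the preimage of any $Dt$-ball of $Z(K)$ is covered by at most $M$ $t$-balls.
\end{lemma}

\begin{proof}
Fix a finite affine open cover of $Z$. All points of a ball have the same reduction, so the ball lies in $U(\cO_K)$ for some $U$ in the cover. Choose generators $b_1,\dots,b_n$ of the coordinate ring of $\phi^{-1}(U)$, and monic polynomials $f_i\in\cO(U)[T]$ with $f_i(b_i)=0$. We may take all these polynomials, for all $U$, to have the same degree $D$.

Let $z$ be a point of the ball, and let $f_{i,z}\in\cO_K[T]$ be the specialization of $f_i$. If $\phi(x)$ lies in the ball, then $v(f_{i,z}(b_i(x)))\geq Dt$. Hence $v(b_i(x)-\alpha)\geq t$ for one of the $D$ roots $\alpha$ of $f_{i,z}$. This leaves at most $D^n$ possibilities for the $t$-ball of $x$.
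\end{proof}

\subsection{Chords}

\subsubsection{}\label{sss:curve}
Let $X_0$ be a smooth projective curve of genus $g\geq2$ over $k$, embedded in its Jacobian $A_0$ by means of a point $o\in X_0(k)$. Fix a model of $(X_0,o)$ over a finite field $\F_q$, and let $F$ be the $q$-Frobenius endomorphism of $A_0$. It is bijective on $A_0(K)$, and
\begin{equation}\label{eq:frob}
v(FP)=q\,v(P),\qquad v_{X_0}(FP)=q\,v_{X_0}(P).
\end{equation}

Over any field, a curve of genus $g\geq2$ is not preserved by a nonzero translation of its Jacobian. Indeed, such a translation would act on the curve without fixed points and trivially on its $\ell$-adic cohomology, whereas the Lefschetz number $2-2g$ is nonzero.

\begin{lemma}\label{lem:chord}
There are constants $\lambda>q$ and $M$ with the following property. If $w\in A_0(K)$ satisfies $1\leq v(w)<q$, then
$$\{x\in X_0(K): v(x-x'-w)\geq\lambda\text{ for some }x'\in X_0(K)\}$$
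is covered by at most $M$ $q$-balls.
\end{lemma}

\begin{proof}
The scheme-theoretic preimage of the origin under the difference map $X_0\times X_0\to A_0$ is the diagonal, which is a Cartier divisor. So this map lifts to a morphism $\phi$ to the blow-up of $A_0$ at the origin. Away from the exceptional divisor the fibers of $\phi$ are finite by \S\ref{sss:curve}. The preimage of the exceptional divisor $\PP^{g-1}$ is the diagonal, on which $\phi$ is the canonical map of $X_0$. Thus $\phi$ is finite. Let $D$ and $M$ be as in Lemma \ref{lem:finite}, and put $\lambda=(D+1)q$.

Suppose $v(x-x'-w)\geq\lambda$. Choose local parameters $T_1,\dots,T_g$ at the origin, and an index $j$ with $v(T_j(w))=v(w)<q$. The values of each $T_i/T_j$ at $w$ and at $x-x'$ differ by an element of valuation at least $\lambda-q$. Hence $\phi(x,x')$ lies in the $Dq$-ball of the lift of $w$ to the blow-up, and Lemma \ref{lem:finite} applies.
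\end{proof}

\subsection{Improving the precision}

We keep the constant $\lambda$ of Lemma \ref{lem:chord}. It will be essential that the number $\eta$ below does not depend on the target precision $c'$.

\begin{prop}\label{prop:key}
Let $0<\delta\leq c'$ and put $\eta=\delta/\lambda$. There is a constant $\kappa_1$, depending only on $X_0,q,\delta,c'$, with the following property. Let $\Gamma^\flat\subset A_0(K)$ be a subgroup generated by $n\geq1$ elements. Then there are subsets $E,S\subset A_0(K)$, each with at most $\kappa_1^n$ elements, such that $v(s)\geq\eta$ for all $s\in S$, and every $P\in\Gamma^\flat$ with $v_{X_0}(P)\geq\delta$ satisfies one of the following conditions:
\begin{enumerate}
\item $v(P-e)\geq\eta$ for some $e\in E$.
\item $v_{X_0}(P-s)\geq c'$ for some $s\in S$.
\end{enumerate}
\end{prop}

\begin{proof}
For $P\in A_0(K)$, let $\bar P\in A_0(k)\subset A_0(K)$ be its reduction. Let $V$ be the $\Z[F,F^{-1}]$-module generated by the points $\gamma-\bar\gamma$, where $\gamma$ runs over the $n$ generators. All elements of $V$ reduce to zero. The group
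$$\Lambda=A_0(k)\oplus V$$
contains $\Gamma^\flat$, and $V=\{P\in\Lambda:v(P)>0\}$.

Every torsion point of $A_0(K)$ lies in $A_0(k)$, so $V$ is torsion-free. Since $F$ satisfies an integral polynomial of degree $2g$ with nonzero constant term, $V$ has rank at most $2gn$. For $t>0$ put $V_t=\{P\in V:v(P)\geq t\}$. Multiplication by $q$ factors through $F$, so $qV_t\subset V_{qt}$. A torsion-free abelian group $G$ of rank at most $2gn$ satisfies $\#(G/qG)\leq q^{2gn}$. Therefore
\begin{equation}\label{eq:index}
\#(V_t/V_{t'})\leq q^{2gn\lceil\log_q(t'/t)\rceil}\qquad(0<t\leq t').
\end{equation}
In particular, $v$ takes only finitely many values in $[t,t')$ on $V$.

Let $\Sigma=\{P\in\Lambda:v_{X_0}(P)\geq\delta\}$. By \eqref{eq:frob} we have $F\Sigma\subset\Sigma$. Call $P\in\Sigma$ \emph{good} if there is $P'\in\Lambda$ with $v(P-P')\geq\eta$ and $v_{X_0}(P')\geq c'$, and \emph{bad} otherwise. Let $S$ be a set of representatives for $V_\eta/V_{c'}$. A good point satisfies (2), with $s$ the representative of $P-P'$. It remains to bound the number of $\eta$-balls which contain a bad point.

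Let $P$ be bad. Then $\bar P\in X_0(k)\subset\Sigma$ and $0<v(P-\bar P)<\eta$. So the number
$$t(P)=\max\{v(P-P'):P'\in\Sigma,\ v(P-P')<\eta\}$$
exists and is positive. Choose $P'$ attaining the maximum, and let $j=j(P)$ be the integer with $1\leq q^jt(P)<q$. The point $F^j(P-P')$ lies in $V_1\setminus V_q$. Moreover
$$q^j\delta\geq\delta/t(P)>\lambda,$$
so the $\lambda$-balls of $F^jP$ and $F^jP'$ both meet $X_0(K)$. Apply Lemma \ref{lem:chord} to one representative $w$ of each coset of $V_\lambda$ contained in $V_1\setminus V_q$. We find that the points $F^{j(P)}P$, for $P$ bad, lie in at most $M\cdot\#(V_1/V_\lambda)$ $q$-balls.

Now let $P_1,P_2$ be bad, put $j_i=j(P_i)$, and suppose that $j_1\leq j_2$ and that $F^{j_1}P_1$ and $F^{j_2}P_2$ lie in the same $q$-ball. The point $P_3=F^{j_2-j_1}P_2$ lies in $\Sigma$, and
$$v(P_1-P_3)\geq q^{1-j_1}>t(P_1).$$
The definition of $t(P_1)$ forces $v(P_1-P_3)\geq\eta$. This has two consequences. If $j_1=j_2$, then $P_1$ and $P_2$ lie in the same $\eta$-ball. In any case, since $P_1$ is bad,
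$$q^{j_2-j_1}\delta\leq v_{X_0}(P_3)<c'.$$
So each $q$-ball accounts for at most $1+\log_q(c'/\delta)$ values of $j$, and for one $\eta$-ball of bad points for each such value. Let $E$ contain one point from each of these $\eta$-balls. The bounds on $\#E$ and $\#S$ follow from \eqref{eq:index}.
\end{proof}

\section{Teichm\"uller lifts}\label{sec:teich}

In this section we show that few Teichm\"uller lifts of points of $X_0$ are close to a given deformation of $X_0$, with bounds that do not depend on the deformation.

\subsection{The universal deformation}

\subsubsection{}\label{sss:def}
Let $\cX$ be the universal deformation of $X_0$, a smooth projective curve over $\cD_0=W[\![t_1,\dots,t_{3g-3}]\!]$. Lift $o$ to a section, and use it to embed $\cX$ in its Jacobian $\cA$. The completed local ring of $\cA$ at the origin of $A_0$ is
$$\cD=\cD_0[\![t_{3g-2},\dots,t_{4g-3}]\!],$$
where the last $g$ variables define the zero section. Let $\fn$ be its maximal ideal and $\mathbf a\in\cA(\cD)$ the tautological point. If $R$ is a $\cD$-algebra and $Q\in\cA(R)$, let $I(Q)\subset R$ be the pullback of the ideal of $\cX$ along $Q+\mathbf a$. This ideal is finitely generated, and its formation commutes with base change.

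For $0<\eta\leq1$, let $\Delta_\eta$ be the set of $\sigma\in\cO^{3g-3}$ whose coordinates have valuation at least $\eta$. Each $\sigma\in\Delta_\eta$ gives a curve $X_\sigma\subset A_\sigma$ over $\cO$, and an identification
$$(X_\sigma\subset A_\sigma)\otimes_\cO\bar\cO_\eta=(X_0\subset A_0)\otimes_k\bar\cO_\eta.$$
A pair $(\sigma,a)$, with $\sigma\in\Delta_\eta$, $a\in A_\sigma(\C)$ and $v(a)\geq\eta$, will be called an \emph{$\eta$-pair}. It amounts to a continuous homomorphism of $W$-algebras $\cD\to\cO$ taking $\fn$ into $\{v\geq\eta\}$.

In formal coordinates, multiplication by $p$ is $T\mapsto pT$ plus terms of degree at least two. So on any abelian scheme over $\cO$,
\begin{equation}\label{eq:contract}
v(Q)\geq\eta\quad\Longrightarrow\quad v(p^mQ)\geq(m+1)\eta.
\end{equation}

\subsubsection{}
Let $\tilde A_0(k)$ be the group of sequences $x=(x_0,x_1,\dots)$ in $A_0(k)$ with $px_{i+1}=x_i$. Let $\tilde X_0(k)$ be the subset where $x_0\in X_0(k)$. For $x\in\tilde A_0(k)$, choose lifts $\hat x_i\in\cA(\cD)$ and put
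$$\langle x\rangle=\lim_{i\to\infty}p^i\hat x_i\in\cA(\cD).$$
If a point vanishes modulo $\fn^j$, with $j\geq1$, then $p$ times that point vanishes modulo $\fn^{j+1}$. So the limit exists and does not depend on the lifts. The map $x\mapsto\langle x\rangle$ is a homomorphism, and $\langle x\rangle$ reduces to $x_0$.

We use the Manin--Mumford theorem of Raynaud \cite{Ra}: over a field of characteristic zero, a curve of genus at least two in its Jacobian contains only finitely many torsion points.

\begin{lemma}\label{lem:test}
There are $x^{(1)},\dots,x^{(l)}\in\tilde X_0(k)$ and an integer $c_0\geq0$ such that
$$p^{c_0}\in I(\langle x^{(1)}\rangle)+\dots+I(\langle x^{(l)}\rangle).$$
\end{lemma}

\begin{proof}
If not, there is a prime $\fp\subset\cD$ which does not contain $p$ and contains $I(\langle x\rangle)$ for all $x\in\tilde X_0(k)$. Let $\Omega$ be an algebraic closure of the fraction field of $\cD/\fp$. It has characteristic zero. The curve $X'=\cX_\Omega-\mathbf a$ contains $\langle x\rangle$ for every $x\in\tilde X_0(k)$. There are infinitely many such points, since $\cA(\cD/\fp)$ injects into $\cA(\Omega)$ and their reductions fill out $X_0(k)$.

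Let $y\in\tilde A_0(k)$ have $y_0=0$. Then $\tilde X_0(k)$ is stable under translation by $y$, so $X'\cap(X'-\langle y\rangle)$ is infinite. Hence $\langle y\rangle$ preserves $X'$, and it is zero in $\cA(\Omega)$ by \S\ref{sss:curve}. Thus the homomorphism $\tilde A_0(k)\to\cA(\Omega)$ factors through $A_0(k)$, which is a torsion group. So $X'$ contains infinitely many torsion points, a contradiction.
\end{proof}

\subsection{Lifting points over the tilt}

\subsubsection{}\label{sss:Y}
Fix $0<\eta\leq1$. Put $c=c_0+1$, and choose an integer $m$ with $m\eta\geq c$. Let $Y\subset A_0$ be the reduced preimage of $X_0$ under multiplication by $p^m$.

The curve $Y$ is irreducible. Indeed, multiplication by $p^m$ is a purely inseparable isogeny followed by an \'etale isogeny onto $A_0$. The first is a homeomorphism, and the pullback of the second to $X_0$ is smooth and connected \cite[Proposition 9.1]{Mi}.

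For $\sigma\in\Delta_\eta$, $Q\in A_\sigma(\C)$ and $y\in A_0(K)$, write $Q\sim y$ if $Q$ and $y$ have the same image in $A_0(\bar\cO_\eta)$. In that case $p^mQ$ is determined by $y$ modulo $p^c$, by \eqref{eq:contract}.

\begin{prop}\label{prop:teich}
There are constants $M_1$ and $\eta_1\in(0,\eta]$ such that, for every $\eta$-pair $(\sigma,a)$, the set
$$Y(\sigma,a)=\{y\in Y(K):v_{X_\sigma}(p^mQ+a)\geq c\text{ for some }Q\sim y\}$$
is covered by at most $M_1$ $\eta_1$-balls.
\end{prop}

\begin{proof}
Cover $Y$ by finitely many affine open subsets, each containing all of the points $x^{(1)}_m,\dots,x^{(l)}_m$ from Lemma \ref{lem:test}. It suffices to treat the points of $U(\cO_K)$ for one such subset $U=\Spec B$. Let $B'$ be the perfection of $B$, and consider the $\cD$-algebra
$$R=(W(B')/p^c)[t_1,\dots,t_{4g-3}]/(t_1,\dots,t_{4g-3})^m.$$
The kernel of $R\to B'$ is nilpotent. So the point of $A_0(B')$ given by $U\subset A_0$ lifts to a point $\hat y\in\cA(R)$. The $W$-module $W(B')/p^c$ is spanned by the Teichm\"uller lifts of any $k$-basis of $B'$. Hence $I(p^m\hat y)$ is generated by finitely many elements
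$$\sum_{j=1}^hf_{ij}\,[b_j],\qquad f_{ij}\in W[t_1,\dots,t_{4g-3}],$$
where $b_1=1,b_2,\dots,b_h\in B'$ are linearly independent over $k$.

Let $(\sigma,a)$ be an $\eta$-pair and $y\in U(\cO_K)$. Since $\cO_K$ is perfect, $y$ extends to a homomorphism $B'\to\cO_K$. Together with $\theta$ and $(\sigma,a)$, this defines a homomorphism of $\cD$-algebras $R\to\cO/p^c$. It takes $\hat y$ to a point of $A_\sigma(\cO/p^c)$ with the same image as $y$ in $A_0(\bar\cO_\eta)$. By \S\ref{sss:Y}, it follows that $y\in Y(\sigma,a)$ if and only if
\begin{equation}\label{eq:linear}
\sum_{j=1}^hf_{ij}(\sigma,a)\,b_j(y)^\sharp\equiv0\pmod{p^c}\qquad\text{for all }i.
\end{equation}

We claim that the coefficients $f_{ij}(\sigma,a)$ do not all have valuation greater than $c_0$. By Lemma \ref{lem:test}, one of the sequences $x=x^{(i)}$ satisfies $v_{X_\sigma}(\langle x\rangle+a)\leq c_0$, where $\langle x\rangle$ is specialized along $(\sigma,a)$. We have $\langle x\rangle=p^mQ$, with $Q=\langle(x_m,x_{m+1},\dots)\rangle\sim x_m$. The sums in \eqref{eq:linear}, taken at $y=x_m\in U(k)$, generate modulo $p^c$ the pullback of the ideal of $X_\sigma$ along $p^mQ+a$. So one of them has valuation at most $c_0$, which proves the claim.

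Choose a coefficient of least valuation, and divide the corresponding congruence by it. We obtain a congruence modulo $p$ with a unit coefficient. By \S\ref{sss:tilt} there are therefore $\gamma_1,\dots,\gamma_h\in\cO_K$, at least one of them a unit, such that
$$v\Bigl(\sum_j\gamma_jb_j(y)\Bigr)\geq1\qquad\text{for all }y\in Y(\sigma,a)\cap U(\cO_K).$$
After raising all the $\gamma_j$ and $b_j$ to a fixed power of $p$, we may assume that the $b_j$ lie in $B$. They remain linearly independent over $k$.

Let $H\subset Y\times\PP^{h-1}$ be the closure of the locus $\sum_jz_jb_j(y)=0$ in $U\times\PP^{h-1}$. It does not depend on $(\sigma,a)$. As $Y$ is an integral curve and the $b_j$ are linearly independent, the projection $H\to\PP^{h-1}$ is finite. For $y$ as above, subtracting $\sum_j\gamma_jb_j(y)$ from $\gamma_1$ gives a point $z$ in the $1$-ball of $(\gamma_1:\dots:\gamma_h)$ with $(y,z)\in H(K)$. The proposition now follows from Lemma \ref{lem:finite}.
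\end{proof}

\section{Uniform bounds}\label{sec:proofs}

\subsection{Subgroups of finite rank}

\subsubsection{}\label{sss:reduce}
We first make two reductions. Let $X_0$ be the special fiber of $X_1$. The moduli stack of curves of genus $g$ is a smooth Deligne--Mumford stack over $W$ \cite{DM}, and $\cD_0$ is the completed local ring of an \'etale chart at $X_0$. The rings $\cO$ and $\cO/p^\delta$ are henselian with residue field $k$. So curves over either ring, with special fiber identified with $X_0$, correspond bijectively to points of this chart specializing to $X_0$. Thus $X_1=X_{\sigma_1}$ for some $\sigma_1$ whose coordinates have positive valuation, and each $X$ in the theorem is $X_\sigma$ with $\sigma\equiv\sigma_1$ modulo $p^\delta$. After decreasing $\delta$, we may assume that $\delta\leq1$ and that all these $\sigma$ lie in $\Delta_\delta$.

An embedding by a divisor of degree one differs from that of \S\ref{sss:def} by translation by a point $b$. Replacing $\Gamma$ by $\Gamma+\Z b$ raises the rank by at most one. So it is enough to consider the curves $X_\sigma\subset A_\sigma$ with $\sigma\in\Delta_\delta$.

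\subsubsection{}\label{sss:constants}
Put $\eta=\delta/\lambda$. Let $c,m,M_1,\eta_1$ be the constants attached to $\eta$ in \S\ref{sss:Y} and Proposition \ref{prop:teich}.

There is $c'\geq\delta$ such that every $e\in A_0(K)$ with $v(e)\geq c'$ equals $p^me'$ for some $e'$ with $v(e')\geq\eta$. To see this, take any $p^m$-th root of $e$ and subtract its reduction, which is killed by $p^m$. This gives a root $e'$ with $v(e')>0$. Since multiplication by $p^m$ is finite, the pullback of the maximal ideal at the origin contains some power of that ideal, say the $D$-th, in the local ring at the origin. So $Dv(e')\geq v(e)$, and $c'=\max(\delta,D\eta)$ will do.

Let $\kappa_1$ be the constant of Proposition \ref{prop:key} for $\delta$ and $c'$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take $\varepsilon=p^{-c}$ and $\rho=p^{-\eta_1}$. Let $\sigma\in\Delta_\delta$, and let $\Gamma\subset A_\sigma(\C)$ have rank $r$. Put $n=r+2g$. Let $\Phi$ be a finite set of points $P\in\Gamma$ with $v_{X_\sigma}(P)\geq c$. It suffices to show that $\Phi$ meets at most $(1+M_1)\kappa_1^n$ $\eta_1$-balls.

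For each $P\in\Phi$ choose $Q\in A_\sigma(\C)$ with $p^mQ=P$. These points generate a group of rank at most $r$, whose torsion subgroup is a finite subgroup of $(\Q/\Z)^{2g}$. This group is therefore generated by $n$ elements. Lift their images in $A_0(\bar\cO_\delta)$ to $A_0(K)$, and let $\Gamma^\flat$ be the group generated by the lifts. For each $P$ we can then choose $Q^\flat\in\Gamma^\flat$ with the same image as $Q$ in $A_0(\bar\cO_\delta)$. Put $P^\flat=p^mQ^\flat$. Since $c\geq\delta\geq\eta_1$, we have $v_{X_0}(P^\flat)\geq\delta$, and the $\eta_1$-ball of $P^\flat$ determines that of $P$.

Let $E$ and $S$ be the sets given by Proposition \ref{prop:key}. The points $P^\flat$ satisfying (1) lie in at most $\kappa_1^n$ $\eta_1$-balls.

Now fix $s\in S$. Choose $s'\in A_0(K)$ with $p^ms'=s$, and $a'\in A_\sigma(\C)$ with $a'\sim s'$. Put $a=p^ma'$. As $v(s)\geq\eta$, we have $v(a)\geq\eta$, so $(\sigma,a)$ is an $\eta$-pair. Suppose that $P^\flat$ satisfies (2) for this $s$. By \S\ref{sss:constants} we can write
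$$P^\flat=z+s+p^me',\qquad z\in X_0(K),\quad v(e')\geq\eta.$$
The point $y=Q^\flat-s'-e'$ satisfies $p^my=z$, so it lies in $Y(K)$. Moreover $Q-a'\sim y$, and $p^m(Q-a')+a=P$. Hence $y\in Y(\sigma,a)$. By Proposition \ref{prop:teich} there are at most $M_1$ possibilities for the $\eta_1$-ball of $y$. Since $v(P^\flat-p^my)\geq\eta$, the same holds for $P^\flat$. Summing over $s\in S$ gives the bound.
\end{proof}

\begin{remark}\label{rem:sharp}
Suppose that $X$ is defined over $W(\F_q)$. The group $J(W(\F_{q^f}))$ has a dense finitely generated subgroup $\Gamma$, whose rank is proportional to $f$. Every point of $X(W(\F_{q^f}))$ is a limit of points of $\Gamma$, and these points occupy about $q^f$ residue discs. So the bound in Theorem \ref{thm:main} must grow exponentially with $r$, whatever $\varepsilon$ and $\rho$ are.
\end{remark}

\subsection{Torsion points}

\begin{proof}[Proof of Theorem \ref{thm:torsion}]
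Apply Theorem \ref{thm:main} to the torsion subgroup, which has rank zero. It remains to bound the number of torsion points in one $\eta_1$-ball.

If $2\leq v(Q)<\infty$, then $v(pQ)=v(Q)+1$, and multiplication by an integer prime to $p$ does not change $v(Q)$. So a torsion point with $v(Q)\geq2$ is zero. Choose an integer $i$ with $i\eta_1\geq2$. By \eqref{eq:contract}, the difference of two torsion points in the same $\eta_1$-ball is killed by $p^i$. We may therefore take $N=\kappa p^{2gi}$.
\end{proof}

\section{Torsion points of unbounded order}\label{sec:orders}

In this section $p\geq5$. We prove Theorem \ref{thm:orders} using curves which cover two elliptic curves with supersingular reduction.

\subsection{A family of curves of genus two}

\subsubsection{}\label{sss:family}
The Hasse invariant of the Legendre family is a polynomial of degree $(p-1)/2$, whose roots are simple and different from $0$ and $1$ \cite[Theorem V.4.1 and its proof]{Si}. Choose $\mu_1,\mu_2\in W$ lifting two distinct roots, and put $\mu=\mu_2+u$. Consider the following curves over $W[\![u]\!]$:
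\begin{align*}
E&:\ y^2=x(x-1)(x-\mu_1),\\
E_u&:\ y'^2=x(x-1)(x-\mu),\\
X_u&:\ z^2=(\mu-\mu_1)(w^2-1)(\mu w^2-\mu_1)\bigl((\mu-1)w^2-\mu_1+1\bigr).
\end{align*}
The sextic has distinct roots modulo $(p,u)$, so $X_u$ is a smooth curve of genus two. We take $(w,z)=(1,0)$ as its base point. The formulas
$$x=\frac{\mu w^2-\mu_1}{w^2-1},\qquad y'=\frac z{(w^2-1)^2},\qquad y=wy'$$
define maps from $X_u$ to $E$ and to $E_u$, taking the base point to the origins. For $u\in\C$ with $|u|<1$ they induce an isogeny from the Jacobian of $X_u$ to $E\times E_u$, because $dx/y$ and $dx/y'$ are linearly independent. Any pair of points $(x,y)\in E$, $(x,y')\in E_u$ with $yy'\neq0$ comes from a point of $X_u$.

\subsubsection{}\label{sss:formal}
We use the parameters $T=-x/y$ and $T'=-x/y'$ on the two formal groups. The function $1/x$ on $E$ lies in $T^2\Z_p[\mu_1][\![T]\!]$. So
$$\psi_u(T)=T\sqrt{\frac{1-\mu_1/x}{1-\mu/x}}\ \in\ T+T^2\Z_p[\mu_1,\mu_2,u][\![T]\!],$$
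and the points of $E$ and $E_u$ with parameters $T$ and $\psi_u(T)$ have the same $x$-coordinate.

Modulo $p$, multiplication by $p$ on the formal group of $E_u$ is a series in $T^p$ whose first coefficient is the Hasse invariant. Modulo $(p,u)$ the formal group has height two. Hence
\begin{equation}\label{eq:mult}
[p]_u(T)=p\,f_0(T)+u\,f_1(T^p)+f_2(T^{p^2}),
\end{equation}
where each $f_i$ is $T$ times a unit of $W[\![u,T]\!]$.

Choose points $\tau_n$ of order $p^n$ in the formal group of $E$, with $[p](\tau_{n+1})=\tau_n$. Since $E$ is defined over $W$ and has supersingular reduction,
$$v(\tau_n)=\frac1{p^{2n-2}(p^2-1)}.$$

\subsection{Moving a point to a torsion point}

\subsubsection{}
Put $\delta=p/(p+1)$, choose $\beta\in\cO$ with $v(\beta)=\delta$, and set $u=\beta U$. Let $\fm\subset\cO\langle U\rangle$ be the ideal of elements of Gauss norm less than one. Define
$$G_n(U)=[p^n]_u(\psi_u(\tau_n))\in\cO\langle U\rangle.$$

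\begin{lemma}\label{lem:zero}
For $n\geq1$ the series $G_n$ has a zero $U_n\in\cO$, and for all $U\in\cO$,
$$v(G_n(U))=\frac{p^2}{p^2-1}+v(U-U_n).$$
\end{lemma}

\begin{proof}
Substitute in \eqref{eq:mult} an element $T\in\alpha(1+\fm)$, where $\alpha\in\cO$ and $0<v(\alpha)<\infty$. The three terms lie in $\alpha_0(1+\fm)$, $\alpha_1U(1+\fm)$ and $\alpha_2(1+\fm)$, for constants with
$$v(\alpha_0)=1+v(\alpha),\qquad v(\alpha_1)=\delta+p\,v(\alpha),\qquad v(\alpha_2)=p^2v(\alpha).$$
If $v(\alpha)<1/(p^2-1)$ the last valuation is strictly the smallest, so $[p]_u(T)\in\alpha_2(1+\fm)$.

We have $\psi_u(\tau_n)\in\tau_n(1+\fm)$. By induction, $[p^{n-1}]_u(\psi_u(\tau_n))$ lies in $\alpha(1+\fm)$ for some $\alpha$ with $v(\alpha)=1/(p^2-1)$. For this $\alpha$ all three valuations equal $p^2/(p^2-1)$. So $G_n=\alpha_1(U-b-h(U))$ with $b\in\cO$ and $h\in\fm$. The map $U\mapsto b+h(U)$ is a contraction of $\cO$, and both assertions follow.
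\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orders}]
For $u=\beta U_n$, the pair $(\tau_n,\psi_u(\tau_n))$ is a point of order $p^n$ of $E\times E_u$. By \S\ref{sss:family} it comes from a point of $X_u$, which is a torsion point of order at least $p^n$. It remains to find a convergent subsequence of the $U_n$.

The reductions of $E$ and $E_0$ are supersingular. So there is $j\geq1$ such that the reductions of $\mu_1$ and $\mu_2$ lie in $\F_{p^{2j}}$, and multiplication by $p^j$ is the $p^{2j}$-Frobenius on both reduced curves. Modulo $(p,u)$, both series $[p^j]$ are then equal to $T^{p^{2j}}$, which commutes with $\psi_u$. Hence for every $U\in\cO$ the points $[p^j]_u(\psi_u(\tau_{n+j}))$ and $\psi_u(\tau_n)$ of $E_u$ lie in the same $\delta$-ball.

For $U=U_{n+j}$ the first of these points is killed by $p^n$. So \eqref{eq:contract} gives $v(G_n(U_{n+j}))\geq n\delta$, and Lemma \ref{lem:zero} gives
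$$v(U_{n+j}-U_n)\geq n\delta-\frac{p^2}{p^2-1}.$$
Thus the sequence $u_n=\beta U_{jn}$ converges in $\beta\cO$.
\end{proof}

\begin{thebibliography}{KRZB16}

\bibitem[Bui96a]{Bu96a}
A.~Buium, \emph{An approximation property for Teichm\"uller points}, Math. Res. Lett. \textbf{3} (1996), 453--457.

\bibitem[Bui96b]{Bu96b}
A.~Buium, \emph{Geometry of $p$-jets}, Duke Math. J. \textbf{82} (1996), 349--367.

\bibitem[BV96]{BV}
A.~Buium and J.~F. Voloch, \emph{Lang's conjecture in characteristic $p$: an explicit bound}, Compositio Math. \textbf{103} (1996), 1--6.

\bibitem[DGH21]{DGH}
V.~Dimitrov, Z.~Gao, and P.~Habegger, \emph{Uniformity in Mordell--Lang for curves}, Ann. of Math. (2) \textbf{194} (2021), 237--298.

\bibitem[DM69]{DM}
P.~Deligne and D.~Mumford, \emph{The irreducibility of the space of curves of given genus}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{36} (1969), 75--109.

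\bibitem[Kat81]{Ka}
N.~Katz, \emph{Serre--Tate local moduli}, Surfaces alg\'ebriques, Lecture Notes in Math., vol.~868, Springer, 1981, pp.~138--202.

\bibitem[KRZB16]{KRZ}
E.~Katz, J.~Rabinoff, and D.~Zureick-Brown, \emph{Uniform bounds for the number of rational points on curves of small Mordell--Weil rank}, Duke Math. J. \textbf{165} (2016), 3189--3240.

\bibitem[K\"uh21]{Ku}
L.~K\"uhne, \emph{Equidistribution in families of abelian varieties and uniformity}, arXiv:2101.10272.

\bibitem[Mil86]{Mi}
J.~S. Milne, \emph{Jacobian varieties}, Arithmetic geometry, Springer, 1986, pp.~167--212.

\bibitem[MS04]{MS}
R.~Moosa and T.~Scanlon, \emph{$F$-structures and integral points on semiabelian varieties over finite fields}, Amer. J. Math. \textbf{126} (2004), 473--522.

\bibitem[Qiu23]{Qiu}
C.~Qiu, \emph{The Manin--Mumford conjecture and the Tate--Voloch conjecture for a product of Siegel spaces}, Algebra Number Theory \textbf{17} (2023), 981--1016.

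\bibitem[Ray83]{Ra}
M.~Raynaud, \emph{Courbes sur une vari\'et\'e ab\'elienne et points de torsion}, Invent. Math. \textbf{71} (1983), 207--233.

\bibitem[Sca98]{Sc98}
T.~Scanlon, \emph{$p$-adic distance from torsion points of semi-abelian varieties}, J. Reine Angew. Math. \textbf{499} (1998), 225--236.

\bibitem[Sca99]{Sc99}
T.~Scanlon, \emph{The conjecture of Tate and Voloch on $p$-adic proximity to torsion}, Internat. Math. Res. Notices (1999), no.~17, 909--914.

\bibitem[Sch12]{Sch}
P.~Scholze, \emph{Perfectoid spaces}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{116} (2012), 245--313.

\bibitem[Sil09]{Si}
J.~H. Silverman, \emph{The arithmetic of elliptic curves}, second ed., Graduate Texts in Mathematics, vol.~106, Springer, 2009.

\bibitem[TV96]{TV}
J.~Tate and J.~F. Voloch, \emph{Linear forms in $p$-adic roots of unity}, Internat. Math. Res. Notices (1996), no.~12, 589--601.

\bibitem[Xie18]{Xie}
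J.~Xie, \emph{Algebraic dynamics of the lifts of Frobenius}, Algebra Number Theory \textbf{12} (2018), 1715--1748.

\end{thebibliography}

\end{document}
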